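\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\gr}{gr}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ord}{\mathrm{ord}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
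\newtheorem*{conj*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title[Hecke orbits and ordinary degenerations]{Hecke orbits and ordinary degenerations\\ of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 The Hecke orbit of a proper subvariety of a Shimura variety of Hodge type is conjectured to be nowhere dense in the $p$-adic topology. We prove this for Siegel modular varieties of every genus on the locus of ordinary semistable reduction, with no restriction on the toric rank. In particular, it holds on the whole totally degenerate locus. The result applies to all primes $p$, all subvarieties defined over $\mathbf{C}_p$, and all isogenies. It is deduced from a general statement about $p$-adic logarithms of the zeros of a power series.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}

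This paper is about the $p$-adic size of the set of abelian varieties isogenous to some member of a given family. Write $C = \mathbf{C}_p$. The first case to consider is a single Tate curve $C^\times / q^{\ZZ}$. The curves isogenous to it are those whose parameter $q'$ satisfies $q^a = (q')^b$ for some integers $a, b \ge 1$. The valuations of these parameters take every positive rational value. Their logarithms, however, all lie on the line $\Qp \cdot \log q$, which is closed in $C$ and has no interior. So the isogeny class is nowhere dense, whereas over the complex numbers every isogeny class of elliptic curves is dense.

The same behaviour is expected for families, according to the following folklore conjecture, recorded by Fu \cite[\S 1]{Fu1}.

\begin{conj*}
 Let $S$ be a Shimura variety of Hodge type over $C$, and $Z \subset S$ a closed subvariety with $\dim Z < \dim S$. Then the union of all the Hecke translates of $Z(C)$ is nowhere dense in $S(C)$.
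\end{conj*}

The difficulty is to control the \emph{closure} of this countable union. It can already be seen for the line $z_2 = 1 + z_1$ in $\Gm^2$. The images of this line under the $p^n$-th power maps accumulate at all the points $(x^\sharp, (1+x)^\sharp)$, where $x \ne 0, -1$ lies in the tilt $C^\flat$. Thus the closure contains a copy of a line in characteristic $p$. In higher dimensions, different directions can be expanded or contracted at unrelated rates. Near a cusp there is a further problem: isogenies of degree prime to $p$ change the valuations of the periods, and give them arbitrary denominators.

\subsection{Results of the paper}

Let $S$ be the moduli space of principally polarised abelian varieties of dimension $g$ with a symplectic level $N$ structure, where $N \ge 3$ is prime to $p$. Every abelian variety over $C$ has semistable reduction. We say that this reduction is \emph{ordinary} if its abelian part is ordinary, and we write $S^{\ord} \subset S(C)$ for the corresponding open and closed subset. It contains abelian varieties of every toric rank $0, \dots, g$, and all those of toric rank $g$.

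\begin{theorem}
 \label{thm:main}
 Let $Z \subsetneq S_C$ be a closed subvariety. Then the set of points of $S^{\ord}$ which are isogenous to a point of $Z(C)$ is nowhere dense in $S^{\ord}$.
\end{theorem}

The isogenies may have any degree, and need not respect the polarisations. So the conjecture holds on $S^{\ord}$. We do not prove it in full: nothing is claimed here about points of non-ordinary reduction.

The closest earlier results known to us are the following. The theorem of Maulik and Poonen on N\'eron--Severi groups \cite{MP} gives nowhere-density statements, in the case of good reduction, for points and for subvarieties with extra endomorphisms. Fu \cite{Fu1} proves nowhere density, for arbitrary $Z$, on certain projective Shimura varieties uniformised by Drinfeld spaces. That proof uses the compactness of $Z$ and the properness of the group action on the period domain, neither of which is available here. Fu has also shown that a rigid-analytic curve can have a dense orbit under a $p$-adic group \cite{Fu2}, so dimension alone cannot be the reason for such a theorem.

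We prove Theorem \ref{thm:main} by exhibiting a dense set of points which are not limits of Hecke translates of $Z$. A sequence of isogenies determines a flag in the character group of the Serre--Tate torus. Each step of this flag has its own rate of contraction, and becomes visible in characteristic $p$ after applying a suitable power of Frobenius. We show, one step at a time, that an equation for $Z$ cannot vanish. The effect of the cusps is controlled by Lemma \ref{lem:values}. Two of the tools come from work on neighbouring problems: ultrapowers were used for the Tate--Voloch conjecture by Scanlon \cite{Scanlon}, and tilting was used for problems of Manin--Mumford and Tate--Voloch type by Xie \cite{Xie} and Qiu \cite{Qiu}.

\section{Formalism of scales}

In this section we set up a language for sequences of elements of $C$ whose valuations tend to $0$ at different speeds. Abelian varieties do not appear until \S\ref{sect:appl}.

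\subsection{Notations}

Let $\cO$ be the ring of integers of $C$, with maximal ideal $\fm$ and residue field $k = \overline{\mathbf{F}}_p$. Let $v$ be the valuation with $v(p) = 1$, and put $W = W(k) \subset \cO$ and $K = W[1/p]$. We fix a homomorphism $\QQ \to C^\times$, written $w \mapsto p^w$, which sends $1$ to $p$. The logarithm is normalised by $\log p = 0$.

Let $C^\flat$ be the tilt of $C$ \cite{Scholze}, with ring of integers $\cO^\flat$ and maximal ideal $\fm^\flat$. Put $\varpi^w = (p^{w/p^i})_{i \ge 0} \in C^\flat$. Then $C^\flat$ is the completed algebraic closure of $k((\varpi))$, and $x \mapsto x^\sharp$ induces an isomorphism $\cO^\flat / \varpi \cong \cO / p$.

The group $\UU = 1 + \fm^\flat$ is a topological $\Qp$-vector space, which we write multiplicatively. The map $\sharp: \UU \to 1 + \fm$ is $\Zp$-linear, continuous, open and surjective. Its kernel is $\varepsilon^{\Zp}$, where $\varepsilon = (1, \zeta_p, \zeta_{p^2}, \dots)$. The map $x \mapsto \log x^\sharp$ is $\Qp$-linear, with kernel $\varepsilon^{\Qp}$.

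The letter $D$ will denote one of the fields $C$ and $C^\flat$. For $m \ge 1$ we define a subfield $L_m \subset D$ by
\[ L_m = K(p^{1/m}) \ \text{ if } D = C, \qquad L_m = k((\varpi^{1/m})) \ \text{ if } D = C^\flat. \]
It is complete, with value group $\frac1m \ZZ$ and residue field $k$, and its algebraic closure is dense in $D$.

\subsection{Scales}
\label{sect:scales}

Fix a non-principal ultrafilter on $\NN$. The words ``almost all'' and ``ultralimit'' refer to it. We write $X^*$ for the ultrapower of a set $X$, so $C^*$ is a valued field with value group $\QQ^*$. An element of $\QQ^*$ is \emph{infinite} if it exceeds every integer. For $a, \delta \in \QQ^*$ with $\delta > 0$, we write $a = O(\delta)$ if $|a| \le M\delta$ for some $M \in \NN$, and $a = o(\delta)$ if $M|a| \le \delta$ for all $M \in \NN$.

The elements $x \in C^*$ such that $v(x) \ge -M\delta$ for some $M \in \NN$ form a valuation ring. Its residue field carries a real-valued valuation $v_\delta$, given by the ultralimit of $v(x)/\delta$. Let $C_\delta$ be the completion of this residue field. An element $x \in \cO^*$ has non-zero image in $C_\delta$ if and only if $v(x) = O(\delta)$.

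\begin{definition}
 A \emph{scale} is either $\delta = 1$, or $\delta = p^{-\nu}$ with $\nu = (\nu_n) \in \NN^*$ infinite. Scales of the second kind are called \emph{small}.
\end{definition}

For each scale there is an isometric embedding $D \hookrightarrow C_\delta$, defined as follows.
\begin{itemize}
 \item If $\delta = 1$, take $D = C$, embedded diagonally. A sequence with ultralimit $x \in C$ has image $x$ in $C_1$.
 \item If $\delta = p^{-\nu}$ is small, take $D = C^\flat$. Since $p$ maps to $0$ in $C_\delta$, we have a ring homomorphism
 \[ (\cO^\flat)^* \longrightarrow (\cO^\flat/\varpi)^* \cong (\cO/p)^* \longrightarrow C_\delta, \qquad (x_n) \longmapsto (x_n^{1/p^{\nu_n}}). \]
 On constant sequences it is an isometry, and this defines the embedding. Again, a sequence with ultralimit $x \in \cO^\flat$ has image $x$.
\end{itemize}
In both cases, a closed subfield of $C_\delta$ containing the images of $W$ and of $p^{\delta/m}$ contains $L_m$.

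\subsection{Coefficient systems}
\label{sect:coeff}

\begin{definition}
 A \emph{coefficient system} consists of:
 \begin{enumerate}
  \item a perfect $k$-algebra $R$ which is a domain, and $k$-algebra maps $y_n: R \to k$, such that each non-zero $f \in R$ satisfies $y_n(f) \ne 0$ for almost all $n$;
  \item finitely many sequences $\kappa_1, \dots, \kappa_s$ in $W$;
  \item finitely many sequences $w_1, \dots, w_r$ in $\QQ_{>0}$.
 \end{enumerate}
\end{definition}

To these data we attach the ring and the group
\[ A = W(R)[X_1, \dots, X_s][[t_1, \dots, t_r]], \qquad \Gamma = \ZZ^* + \ZZ w_1 + \dots + \ZZ w_r \subset \QQ^*. \]
Let $\phi_n: A \to \cO$ be the map given by $W(y_n)$, $X_i \mapsto \kappa_{i,n}$ and $t_j \mapsto p^{w_{j,n}}$, and let $\phi: A \to \cO^*$ be the resulting homomorphism. We use $A$ as a name for the whole system.

The ring $A$ need not be Noetherian, but the following substitute is enough.

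\begin{lemma}
 \label{lem:finite}
 Let $(h_\lambda)_{\lambda \in \Lambda}$ be a family of elements of $A$, and let $I = (p, t_1, \dots, t_r)$. There are a finite subset $\Lambda_0 \subseteq \Lambda$ and a non-zero $f \in R$ with the following property: for every $\lambda \in \Lambda$ and $b \ge 1$, there is an $a \ge 0$ such that
 \[ [f]^a h_\lambda \in I^b + \sum_{\lambda' \in \Lambda_0} A h_{\lambda'}. \]
\end{lemma}

\begin{proof}
 Let $J$ be the ideal generated by the $h_\lambda$. The graded ring $\gr_I A$ is a polynomial ring over $R$ in finitely many variables; fix a monomial order on it. By Dickson's lemma, there are finitely many non-zero homogeneous $g_i \in \gr_I J$ such that the leading monomial of any non-zero homogeneous element of $\gr_I J$ is divisible by that of some $g_i$. Let $f$ be the product of the leading coefficients of the $g_i$. By the division algorithm, the $g_i$ generate $(\gr_I J)[1/f]$.

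 Lift the $g_i$ to $J$. The lifts lie in an ideal $J_0$ generated by finitely many $h_\lambda$. If $h \in J \cap I^b$, then $[f]^a h \in J_0 + (J \cap I^{b+1})$ for some $a$. The result follows by induction on $b$.
\end{proof}

For almost all $n$, the element $\phi_n([f])$ is a unit. Since the valuations of $\phi_n(I^b)$ tend to infinity with $b$, for these $n$ we have
\begin{equation}
 \label{eq:min}
 v(\phi_n h_\lambda) \ge \min_{\lambda' \in \Lambda_0} v(\phi_n h_{\lambda'}) \quad \text{for all } \lambda \in \Lambda.
\end{equation}

\begin{lemma}
 \label{lem:values}
 If $h \in A$ and $\phi(h) \ne 0$, then $v(\phi h) \in \Gamma$.
\end{lemma}

\begin{proof}
 This is clear if $r = 0$, so suppose $r \ge 1$. Let $P$ be the group of $\alpha \in \ZZ^r$ with $\langle \alpha, w \rangle \in \ZZ^*$. It is finitely generated, so for almost all $n$ we have $\langle \alpha, w_n \rangle \in \ZZ$ for every $\alpha \in P$.

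 Put $\Lambda = \ZZ^r / P$, and write $h = \sum_{\lambda \in \Lambda} h_\lambda$, where $h_\lambda$ collects the monomials $t^\alpha$ with $\alpha \in \lambda$. Then $\phi(h_\lambda) \in p^{\langle \alpha, w\rangle} K^*$ for any $\alpha \in \lambda$. So the non-zero $\phi(h_\lambda)$ have valuations in $\Gamma$, and these valuations are pairwise distinct.

 Apply Lemma \ref{lem:finite} to the $h_\lambda$, and put $\mu_n = \min_{\lambda' \in \Lambda_0} v(\phi_n h_{\lambda'})$. For $\lambda \notin \Lambda_0$, take the component of degree $\lambda$ in the relation given by that lemma; the ideal $I^b$ is stable under this operation. The coefficient of $h_{\lambda'}$ then has degree $\lambda - \lambda' \ne 0$, so it lies in $(t_1, \dots, t_r)$. Hence, for almost all $n$,
 \[ v(\phi_n h_\lambda) \ge \mu_n + \min_j w_{j,n} \quad \text{for all } \lambda \notin \Lambda_0. \]
 It follows that $v(\phi h) = (\mu_n)$, which lies in $\Gamma$.
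\end{proof}

Let $T$ be a finite tuple of variables, and let $G \in A[[T]]$. For a tuple $u = (u_n)$ of elements of $\fm^*$, we define $G(u) = \big(\phi_n(G)(u_n)\big)_n \in \cO^*$. We define $\mu(G) \in \QQ^* \cup \{\infty\}$ to be the least valuation of $\phi(b)$, as $b$ runs over the coefficients of $G$. By \eqref{eq:min}, this minimum exists; moreover, for almost all $n$, its $n$-th term is a lower bound for the valuations of \emph{all} the coefficients of $\phi_n(G)$. So $v(G(u)) \ge \mu(G)$. By Lemma \ref{lem:values}, we have $\mu(G) \in \Gamma \cup \{\infty\}$.

For a scale $\delta$, let $\Gamma_\delta \subset \RR$ be the group of ultralimits of $\gamma / \delta$, for $\gamma \in \Gamma$ with $\gamma = O(\delta)$.

\begin{definition}
 The system $A$ is \emph{adapted to $\delta$, with index $m$}, if $\delta/m$ is one of the $w_j$ and $\Gamma_\delta \cap \QQ = \frac1m \ZZ$.
\end{definition}

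\begin{lemma}
 \label{lem:adapt}
 Any coefficient system becomes adapted to a given scale $\delta$ after adding one more sequence $w_j$.
\end{lemma}

\begin{proof}
 The group $\Gamma/\ZZ^*$ is finitely generated, and the subgroup of elements of $\Gamma$ which are $O(1)$ meets $\ZZ^*$ in $\ZZ$. So this subgroup is finitely generated, and hence so is $\Gamma_\delta$. Thus $(\Gamma_\delta + \ZZ) \cap \QQ = \frac1m\ZZ$ for some $m$. Adding the sequence $\delta/m$ replaces $\Gamma_\delta$ by $\Gamma_\delta + \frac1m \ZZ = \Gamma_\delta + \ZZ$.
\end{proof}

\section{Free tuples}

We now construct the points which will turn out not to be limits of Hecke translates.

\subsection{Existence}

For a finite tuple $c$ in the maximal ideal $\fm_D$ of $D$, let $\cO_{L_m}[[c]] \subset D$ be the ring of values at $c$ of power series over $\cO_{L_m}$.

\begin{definition}
 A finite tuple $x$ in $\fm_D$ is \emph{free over $c$} if, for every $m \ge 1$, no non-zero power series with coefficients in $\cO_{L_m}[[c]]$ vanishes at $x$. If $c$ is empty, we say that $x$ is \emph{free}.
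\end{definition}

Suppose that each $x_i$ is free over $(c, x_1, \dots, x_{i-1})$. Then $x$ is free over $c$, as one sees by expanding in the last variable and using induction.

\begin{lemma}
 \label{lem:baire}
 The set of elements of $\fm_D$ which are not free over $c$ is meagre.
\end{lemma}

\begin{proof}
 Fix $L = L_m$ and an integer $e \ge 1$. For $H = \sum h_i Y^i$, put $v_e(H) = \min_i (v(h_i) + i/e)$. Let $E$ be the set of $x$ with $v(x) \ge 1/e$ which are zeros of some $H$, with coefficients in $\cO_L[[c]]$, such that $v_e(H) \le e$. As $m$ and $e$ vary, these sets cover the set in question. So it suffices to show that $E$ is nowhere dense.

 Take $a \in D$ with $v(a) \ge 1/e$, and an integer $\rho \ge 1$. We shall find $\sigma \in \QQ \cap (\rho, \rho+1)$ such that the open set $\{ v(x - a) = \sigma\}$ misses $E$.

 Put $M = e^2(\rho + 1)$. Choose a finite extension $L'/L$ containing approximations to $a$ and to the entries of $c$, with errors of valuation greater than $M$. Then every element of $\cO_L[[c, a]]$ of valuation at most $M$ has valuation in $v(L'^\times)$. Choose $\sigma$ so that $i\sigma \notin v(L'^\times)$ for $1 \le i \le M$.

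 Let $H$ be as above, and write $H(a + Y) = \sum h_i' Y^i$, so that $h_i' \in \cO_L[[c, a]]$. The valuation $v_e$ is unchanged by this translation, so
 \[ \min_i \big(v(h_i') + i\sigma\big) \le e\sigma \cdot v_e(H) \le M. \]
 Now suppose $v(x - a) = \sigma$. At least one term $h_i'(x-a)^i$ has valuation at most $M$. All such terms have $i \le M$, so their valuations are distinct by the choice of $\sigma$. Hence $H(x) \ne 0$.
\end{proof}

\begin{lemma}
 \label{lem:eps}
 The element $\varepsilon - 1 \in \fm^\flat$ is free.
\end{lemma}

\begin{proof}
 Otherwise $\varepsilon$ would be algebraic over $k((\varpi))$, by Weierstrass preparation. The group $\Gal(\overline K/K(p^{1/p^\infty}))$ acts on $C^\flat$ fixing $k((\varpi))$, and it acts on $\varepsilon$ through the cyclotomic character. This character has infinite image on that group, by the standard fact that $K(p^{1/p^\infty}) \cap K(\mu_{p^\infty})$ is finite over $K$. So $\varepsilon$ has infinitely many conjugates over $k((\varpi))$.
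\end{proof}

\begin{definition}
 \label{def:generic}
 Let $c$ be a finite tuple in $\fm$. A point $\ell \in (p^2\cO)^d$ is \emph{generic over $c$} if it is free over $c$, and there exist $\eta_1, \dots, \eta_d \in \UU$, with $\eta_j^\sharp = \exp(\ell_j)$, such that $(\varepsilon - 1, \eta_1 - 1, \dots, \eta_d - 1)$ is free.
\end{definition}

\begin{proposition}
 \label{prop:generic}
 The points which are generic over $c$ are dense in $(p^2\cO)^d$.
\end{proposition}

\begin{proof}
 We choose the $\eta_j$ in turn, requiring $\eta_j^\sharp$ to lie in the exponential of a given ball. We put $\ell_j = \log \eta_j^\sharp$. We need $\eta_j - 1$ to be free over $(\varepsilon - 1, \eta_1 - 1, \dots, \eta_{j-1} - 1)$, and $\ell_j$ to be free over $(c, \ell_1, \dots, \ell_{j-1})$. The map $\eta \mapsto \log \eta^\sharp$ is continuous and open, so by Lemma \ref{lem:baire} each condition excludes a meagre set of $\eta_j$. Baire's theorem provides $\eta_j$, and Lemma \ref{lem:eps} completes the proof.
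\end{proof}

\subsection{Descent of relations}

The next lemma allows freeness to be used with coefficients in larger fields.

\begin{lemma}
 \label{lem:descent}
 Let $\delta$ be a scale, and let $B \subseteq C_\delta$ be a closed subfield containing $L = L_m$, such that $v_\delta(B^\times) \cap \QQ = \frac1m\ZZ$. Suppose that $\sum_i b_i x_i = 0$, where the $b_i \in B$ are bounded and not all zero, and the $x_i \in D$ tend to $0$. Then $\sum_i a_i x_i = 0$ for some $a_i \in \cO_L$ which are not all zero.
\end{lemma}

\begin{proof}
 Since $L$ is complete and discretely valued, the Hahn--Banach theorem holds over $L$, and finite-dimensional normed $L$-spaces have orthogonal bases \cite{vR}. Choose a bounded $L$-linear map $\psi: B \to L$ which does not kill all the $b_i$. After rescaling, we may assume $v(\psi b) \ge v_\delta(b)$ for all $b \in B$.

 Consider a finite partial sum $\sum_{i \le M} b_i x_i$. Choose an orthogonal basis $(f_j)$ of the $L$-span of $x_1, \dots, x_M$. As $D$ and $L$ have the same residue field, the rational numbers $v(f_j)$ are distinct modulo $\frac1m\ZZ$. So they are distinct modulo $v_\delta(B^\times)$.

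 Expanding the $x_i$ in this basis, we write the partial sum as $\sum_j b_j' f_j$ with $b_j' \in B$. Its non-zero terms have distinct valuations, and $\sum_{i \le M} \psi(b_i) x_i = \sum_j \psi(b_j') f_j$. Therefore
 \[ v\Big(\sum_{i \le M} \psi(b_i) x_i\Big) \ge v_\delta\Big(\sum_{i \le M} b_i x_i\Big). \]
 Letting $M \to \infty$ gives $\sum_i \psi(b_i) x_i = 0$. The $\psi(b_i)$ are bounded, so we can clear denominators.
\end{proof}

\section{The nowhere-density criterion}

\subsection{Passing between scales}

\begin{definition}
 A finite tuple $u$ in $\fm^*$ is \emph{negligible at the scale $\delta$} if
 \[ v(G(u)) = \mu(G) + o(\delta) \]
 for every coefficient system $A$, and every $G \in A[[T]]$ with $\mu(G) < \infty$.
\end{definition}

The empty tuple is negligible at every scale.

\begin{proposition}
 \label{prop:key}
 Let $u$ be negligible at $\delta$, and let $A$ be adapted to $\delta$ with index $m$. Let $x$ be a finite tuple in $\fm^*$ whose image $\bar x$ in $C_\delta$ has entries in $\fm_D$. Let $G_1, \dots, G_a \in A[[T, Y]]$, and suppose that $b$ is a coefficient of one of these series, with
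 \[ v(\phi b) = \min_j \mu(G_j) < \infty. \]
 Write $g_j$ for the image of $G_j(u, x)/\phi(b)$ in $C_\delta$.

 If $\sum_j c_j g_j = 0$ for some $c_j \in D$, then there exist $H_j \in \cO_{L_m}[[Y]]$, not all zero, such that $\sum_j c_j H_j(\bar x) = 0$.
\end{proposition}

\begin{proof}
 The values $G(u)$, for $G \in A[[T]]$, form a subring of $C^*$. By Lemma \ref{lem:values} and the hypothesis on $u$, each non-zero element of its fraction field has valuation $\gamma + o(\delta)$ for some $\gamma \in \Gamma$. Take the elements of this field which have an image in $C_\delta$, and let $B$ be the closure of the field formed by these images. Then $v_\delta(B^\times) \subseteq \Gamma_\delta$. Also $B$ contains the images of $W$ and $p^{\delta/m}$, and hence contains $L_m$. So Lemma \ref{lem:descent} applies to $B$.

 Write $G_j = \sum_\alpha G_{j,\alpha}(T) Y^\alpha$, and let $b_{j,\alpha} \in B$ be the image of $G_{j,\alpha}(u)/\phi(b)$. These elements are integral. If $b$ is a coefficient of $G_{j,\alpha}$, then $\mu(G_{j,\alpha}) = v(\phi b)$; since $u$ is negligible, the corresponding $b_{j,\alpha}$ is non-zero.

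 The terms with $|\alpha| \ge M$ contribute to $G_j(u,x)/\phi(b)$ an element of valuation at least $M \min_i v(x_i)$. So $g_j = \sum_\alpha b_{j,\alpha} \bar x^\alpha$ in $C_\delta$. The result follows by applying Lemma \ref{lem:descent} to the relation $\sum_{j,\alpha} b_{j,\alpha} \cdot c_j \bar x^\alpha = 0$.
\end{proof}

\begin{corollary}
 \label{cor:step}
 Let $u$ be negligible at a small scale $\delta$, and let $x$ be a tuple in $\fm^*$ whose image in $C_\delta$ is a free tuple in $\fm^\flat$. Then $(u, x)$ is negligible at every scale $\delta'$ such that $\delta = o(\delta')$.
\end{corollary}

\begin{proof}
 Let $G \in A[[T,Y]]$ with $\mu(G) < \infty$. Enlarging $A$ changes neither $\mu(G)$ nor $G(u,x)$, so by Lemma \ref{lem:adapt} we may assume that $A$ is adapted to $\delta$. Apply the proposition with $a = 1$, $G_1 = G$ and $c_1 = 1$. Since $\bar x$ is free, we must have $g_1 \ne 0$. This says that $v(G(u,x)) = \mu(G) + O(\delta)$.
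\end{proof}

\subsection{The statement}
\label{sect:input}

We suppose given the following:
\begin{itemize}
 \item a finitely generated $k$-algebra $R_0$;
 \item a perfect ring $R \supseteq R_0$ which is integral over $R_0$;
 \item an element $F \in C \otimes_W W(R)[[t_1, \dots, t_r, T_1, \dots, T_d]]$ (an uncompleted tensor product).
\end{itemize}
For a $k$-point $y$ of $\Spec R$ and $w \in \QQ_{>0}^r$, let $F_{y,w} \in C[[T]]$ be the series obtained by specialising at $y$ and putting $t_j = p^{w_j}$. It has bounded coefficients. We assume that \emph{every $F_{y,w}$ is non-zero}. Put
\[ \Sigma_{y,w} = \big\{ \gamma \cdot \log u \ :\ \gamma \in \GL_d(\Qp),\ u \in (1+\fm)^d,\ F_{y,w}(u - 1) = 0 \big\} \subset C^d. \]
Let $\Sigma$ be the set of $\ell \in C^d$ for which there exist a $k$-point $y_0$ of $\Spec R_0$, and a $w$, such that $\ell \in \Sigma_{y,w}$ for \emph{every} $y$ above $y_0$.

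\begin{theorem}
 \label{thm:local}
 The set $\Sigma$ is nowhere dense in $C^d$.
\end{theorem}

After rescaling, we may assume that $F \in W[c] \otimes_W W(R)[[t,T]]$, for a finite tuple $c$ in $\fm$. The set $\Sigma$ is stable under multiplication by $\Qp^\times$. So, by Proposition \ref{prop:generic}, it suffices to show that its closure contains no point which is generic over $c$.

Suppose then that $\ell$ is generic over $c$, with $\eta_1, \dots, \eta_d$ as in Definition \ref{def:generic}, and that $\ell_n \in \Sigma \cap (p^2\cO)^d$ is a sequence tending to $\ell$. The rest of this section derives a contradiction. We discard sets of indices outside the ultrafilter without comment.

\subsection{Choice of coordinates}

Let $y_{0,n}$ and $w_n$ be attached to $\ell_n$ as in the definition of $\Sigma$. The elements of $R_0$ which vanish at almost all the $y_{0,n}$ form a prime ideal $\fp_0$. It is finitely generated, so almost all the $y_{0,n}$ factor through $R_0/\fp_0$.

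Choose a prime $\fp$ of $R$ above $\fp_0$. Then $R/\fp$ is a perfect domain, integral over $R_0/\fp_0$, so each $y_{0,n}$ extends to a $k$-point $y_n$ of $R/\fp$. Every non-zero element of $R/\fp$ divides a non-zero element of $R_0/\fp_0$, and hence is non-zero at almost all the $y_n$. We replace $R$ by $R/\fp$. The pair $(R, (y_n))$ is now as in the definition of a coefficient system.

Since $\ell_n \in \Sigma_{y_n, w_n}$, there are $u_n \in (1+\fm)^d$ and $\gamma_n \in \GL_d(\Qp)$ with
\begin{equation}
 \label{eq:zero}
 F_{y_n, w_n}(u_n - 1) = 0, \qquad \log u_n = \gamma_n \ell_n.
\end{equation}
As $\sharp$ is open, we can choose $\eta_{j,n} \in \UU$, tending to $\eta_j$, with $\eta_{j,n}^\sharp = \exp(\ell_{j,n})$. Put $\eta_{0,n} = \eta_0 = \varepsilon$. Choose also $\tilde u_{l,n} \in \UU$ with $\tilde u_{l,n}^\sharp = u_{l,n}$, for $1 \le l \le d$. The kernel of $x \mapsto \log x^\sharp$ is $\varepsilon^{\Qp}$, so
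\begin{equation}
 \label{eq:matrix}
 \tilde u_{l,n} = \prod_{j=0}^d \eta_{j,n}^{M_{lj,n}}
\end{equation}
for a $d \times (d+1)$ matrix $M_n$ over $\Qp$ whose last $d$ columns form $\gamma_n$. Let $M$ be the resulting matrix over $\Qp^*$, and $M_l$ its $l$-th row. The valuation of a vector will mean the least valuation of its entries.

For $\nu \in \ZZ^*$ with $\nu \ge 0$, define a subspace of the space of row vectors by
\[ V(\nu) = \{ x \in \Qp^d : v(xM) \ge -\nu - e \text{ for some } e \in \NN\}. \]
These subspaces increase with $\nu$. So they form a finite flag
\[ V(0) = V_0 \subsetneq V_1 \subsetneq \dots \subsetneq V_h = \Qp^d. \]
We make two adjustments. Both preserve \eqref{eq:zero} and \eqref{eq:matrix}, the non-vanishing of the $F_{y,w}$, and the ring $W[c] \otimes_W W(R)[[t,T]]$ in which $F$ lies.

First, we apply an automorphism of the formal torus, given by an element of $\GL_d(\Zp)$, to make the standard basis compatible with the flag. Thus $\{1, \dots, d\} = I_0 \sqcup \dots \sqcup I_h$, where the basis vectors indexed by $I_0 \cup \dots \cup I_i$ span $V_i$.

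Second, we choose $e \in \NN$ such that $v(p^e M_l) \ge 2$ for all $l \in I_0$. We replace $u_n$, $\tilde u_n$, $\gamma_n$ and $M_n$ by $u_n^{p^e}$, $\tilde u_n^{p^e}$, $p^e\gamma_n$ and $p^e M_n$. We replace $F$ by its norm $F'$ along the finite free map $T \mapsto (1+T)^{p^e} - 1$, which satisfies
\[ F'_{y,w}(u^{p^e} - 1) = \prod_{\zeta \in (\mu_{p^e})^d} F_{y,w}(\zeta u - 1). \]
This does not change the flag. Applying $\sharp$ to \eqref{eq:matrix}, we now have
\begin{equation}
 \label{eq:bounded}
 u_{l,n} = \exp\Big(p^2 \sum_{j=1}^d \kappa_{lj,n}\, \ell_{j,n}\Big) \quad \text{for } l \in I_0,
\end{equation}
where $\kappa_{lj,n} = p^{-2} M_{lj,n} \in \Zp$. The rows of the matrix $(\kappa_{lj,n})_{l \in I_0,\, 1 \le j \le d}$ are linearly independent, since $\gamma_n$ is invertible.

\begin{lemma}
 \label{lem:negl}
 The tuple $u' = (u_l - 1)_{l \notin I_0}$ is negligible at the scale $1$.
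\end{lemma}

\begin{proof}
 For $1 \le i \le h$, put $\nu_i = -\min_{l \in I_i} v(M_l)$. The definition of the flag shows that $V(\nu_i) = V_i$, and that $\nu_1$ and the differences $\nu_{i+1} - \nu_i$ are infinite. So the $\delta_i = p^{-\nu_i}$ are small scales, with $\delta_{i+1} = o(\delta_i)$.

 For $l \in I_i$, let $\lambda_l \in \Zp^{d+1}$ be the ultralimit of $p^{\nu_i} M_l$. We claim that, for fixed $i$, these vectors are linearly independent. Suppose $\sum_{l \in I_i} x_l \lambda_l = 0$, and regard $x$ as an element of $\Qp^d$. If $x \ne 0$, put $\nu = \max(0, -v(xM))$. Then $x \in V(\nu)$, and $\nu_i - \nu$ is infinite. So $V(\nu)$ does not contain $V_i$, and hence lies in $V_{i-1}$. This is impossible, since $x$ is non-zero and supported on $I_i$.

 By \eqref{eq:matrix}, for $l \in I_i$ the sequence $(\tilde u_l - 1)^{p^{\nu_i}} = \tilde u_l^{\,p^{\nu_i}} - 1$ has ultralimit
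 \[ \bar x_l = \prod_{j=0}^d \eta_j^{\lambda_{lj}} - 1 \in \fm^\flat. \]
 The elements $\tilde u_l - 1$ and $u_l - 1$ correspond under $\cO^\flat/\varpi \cong \cO/p$. So, by \S\ref{sect:scales}, the image of $u_l - 1$ in $C_{\delta_i}$ is $\bar x_l$.

 The $\lambda_l$ define an injection $\Zp^{I_i} \to \Zp^{d+1}$, and hence an injection of completed group algebras over $\cO_{L_m}$. Since $(\eta_j - 1)_{0 \le j \le d}$ is free, it follows that $(\bar x_l)_{l \in I_i}$ is free. We now start from the empty tuple and apply Corollary \ref{cor:step} at the scales $\delta_h, \delta_{h-1}, \dots, \delta_1$ in turn.
\end{proof}

\subsection{The contradiction}

Let $A$ be the coefficient system given by $(R, (y_n))$, the sequences $\kappa_{lj}$ (with variables $X_{lj}$), and the components of $(w_n)$. By Lemma \ref{lem:adapt}, we may add a variable $t_0$, with $\phi(t_0) = p^{1/m}$, so that $A$ is adapted to the scale $1$ with index $m$.

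After multiplying $F$ by a power of $p$, we can write $F = \sum_j c_j' F_j$, where the $c_j' \in W[c]$ are linearly independent over $L_m = K(p^{1/m})$, and $F_j \in W[p^{1/m}] \otimes_W W(R)[[t,T]]$. We lift each $F_j$ to $A[[T]]$ by writing $t_0$ in place of $p^{1/m}$. Then we substitute
\[ T_l = \exp\Big(p^2 \sum_{i=1}^d X_{li} Y_i\Big) - 1 \qquad (l \in I_0). \]
These series have coefficients in $\Zp[X]$ and no constant term. So we obtain series $G_j \in A[[T', Y]]$, where $T' = (T_l)_{l \notin I_0}$.

The series $\sum_j c_j'\, \phi_n(G_j)$ is the composite of $F_{y_n,w_n}$ with a map of formal polydiscs over $C$. The differential of this map is surjective, because the rows of $(\kappa_{li,n})$ are independent. So the composite is non-zero, and hence $\min_j \mu(G_j) < \infty$.

Let $x \in (\fm^*)^d$ be the sequence $(\ell_n)$; its image in $C_1$ is $\ell$. By \eqref{eq:zero} and \eqref{eq:bounded}, we have
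\[ \sum_j c_j'\, G_j(u', x) = 0. \]
By Lemma \ref{lem:negl}, we can apply Proposition \ref{prop:key} at the scale $1$. It gives $H_j \in \cO_{L_m}[[Y]]$, not all zero, such that $H = \sum_j c_j' H_j$ vanishes at $\ell$. The series $H$ is non-zero, since the $c_j'$ are independent over $L_m$, and its coefficients lie in $\cO_{L_m}[[c]]$. This contradicts the freeness of $\ell$ over $c$, and proves Theorem \ref{thm:local}. \qed

\section{Some applications}
\label{sect:appl}

\subsection{Subvarieties of tori}

We begin with a case which needs no moduli theory.

\begin{theorem}
 Let $Z \subsetneq \Gm^d$ be a closed subvariety over $C$. Then $\GL_d(\Qp) \cdot \log Z(C)$ is nowhere dense in $C^d$. In particular, the union of the sets $\alpha^{-1}(\beta(Z(C)))$, over all isogenies $\alpha, \beta$ of $\Gm^d$, is nowhere dense in $(C^\times)^d$.
\end{theorem}

\begin{proof}
 Divide $Z(C)$ into finitely many pieces according to the signs of the $v(z_i)$. After permuting and inverting coordinates, we may assume that $v(z_i) > 0$ for $i \le r$, and $v(z_i) = 0$ for $i > r$. Choose a non-zero polynomial vanishing on $Z$. Let $R_0 = k[\xi_1^{\pm1}, \dots, \xi_d^{\pm1}]$, and let $R$ be its perfection. Define $F$ by substituting $z_i = [\xi_i]\, t_i (1 + T_i)$ in this polynomial, with $t_i = 1$ for $i > r$. The first assertion is then Theorem \ref{thm:local}. The second follows because $\log$ is continuous and open.
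\end{proof}

\subsection{Abelian varieties}

We now regard $S$ as a smooth scheme over $W$, of relative dimension $d = g(g+1)/2$, with Hodge line bundle $\omega$. We recall the standard facts that we need.

\subsubsection{Uniformisation}

An abelian variety $\mathcal{A}$ over $C$ is, functorially, a rigid-analytic quotient $\mathcal{G}/\iota(Y)$. Here $\mathcal{G}$ is an extension of an abelian scheme over $\cO$ by a split torus $\mathcal{T}$, and $\iota: Y \to \mathcal{G}(C)$ is a lattice \cite{BL}. Our choice of the $p^w$ gives a functorial decomposition
\[ \mathcal{G}(C) = \mathcal{G}(\cO) \times (X_\bullet(\mathcal{T}) \otimes \QQ). \]
Projecting $\iota$ to the first factor, we obtain a 1-motive $\mathcal{A}^\circ = [Y \to \mathcal{G}]$ over $\cO$, which is functorial in $\mathcal{A}$. This construction is due to Raynaud \cite{Raynaud}. The reduction of $\mathcal{A}$ is ordinary if and only if the $p$-divisible group of $\mathcal{A}^\circ_k$ is ordinary, and this condition is invariant under isogeny.

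\subsubsection{Boundary charts}

We use a smooth toroidal compactification of $S$ and the description of its formal completions along the strata; see \cite[IV.5--6]{FC}, and \cite[Ch.~V]{FC} for modular forms. This description provides finitely many charts, each consisting of:
\begin{itemize}
 \item a smooth $W$-scheme $\Xi$ of finite type and relative dimension $d$, which classifies principally polarised 1-motives with level structure;
 \item an action of a torus on $\Xi$, which modifies the map $\iota$;
 \item cocharacters $\chi_1, \dots, \chi_r$ of this torus, spanning a smooth cone.
\end{itemize}
One of the charts is $\Xi = S$, with $r = 0$. For $w \in \QQ_{>0}^r$ and $z \in \Xi(\cO)$, let $\pi_w(z) \in S(C)$ be the abelian variety uniformised by the 1-motive $\prod_j \chi_j(p^{w_j}) \cdot z$. These maps have the following properties.
\begin{enumerate}[(a)]
 \item Each $\pi_w: \Xi(\cO) \to S(C)$ is a local analytic isomorphism, and $\pi_w(z)^\circ$ is the 1-motive underlying $z$.
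 \item As the chart and $w$ vary, the images of the $\pi_w$ cover $S(C)$.
 \item A modular form $f$ of weight $e$ over $W$ has a Fourier--Jacobi expansion
 \[ f(\pi_w(z)) = \sum_{\alpha \in \NN^r} f_\alpha(z)\, p^{\langle \alpha, w\rangle}, \qquad f_\alpha \in H^0(\Xi, \omega^e). \]
\end{enumerate}

\subsubsection{Serre--Tate coordinates}

Deformations of a 1-motive over $k$ are equivalent to deformations of its $p$-divisible group \cite{BM}. So the theory of \cite{Katz} applies at the ordinary points of $\Xi$. A point $z \in \Xi(\cO)$ with ordinary special fibre has a Serre--Tate pairing, with values in $1 + \fm$, which is functorial for homomorphisms of 1-motives. On choosing a basis of the Tate module of the \'etale part of the special fibre, this pairing becomes a symmetric $g \times g$ matrix, which we regard as a point $q(z) \in (1+\fm)^d$. The entries of $q - 1$ are formal coordinates on the residue disc.

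For $x \in S^{\ord}$, let $\cL(x) \subset C$ be the $\Qp$-span of the logarithms of the values of the Serre--Tate pairing of $x^\circ$. By functoriality, $\cL(x)$ depends only on the isogeny class of the underlying abelian variety. By (a), the entries of $\log q(z)$ span $\cL(\pi_w(z))$.

We also need these coordinates in families. Cover the ordinary locus of $\Xi_k$ by finitely many affine open subschemes $\cY \subseteq \Xi$, with ordinary special fibres, on which $\omega$ is trivial. Write $\cY_k = \Spec R_0$. Let $R$ be the perfection of the coordinate ring of the Igusa tower over $\cY_k$. Then $R$ contains $R_0$ and is integral over it, and a $k$-point $y$ of $R$ is a $k$-point of $\cY$ together with a basis as above.

Over the perfect ring $R$, the $p$-divisible group is $\mu_{p^\infty}^g \times (\Qp/\Zp)^g$. So the entries of $T = q - 1$ are functions on the completion of $\cY_{W(R)}$ along the tautological $R$-point. They are coordinates at every closed point of $\Spec R$, so this completion is $\Spf W(R)[[T]]$. We obtain a homomorphism
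\begin{equation}
 \label{eq:ST}
 H^0(\cY, \cO_{\cY}) \longrightarrow W(R)[[T_1, \dots, T_d]],
\end{equation}
whose specialisation at each $y$ is the Serre--Tate expansion at $y$.

\subsubsection{Proof of Theorem \ref{thm:main}}

Since $\omega$ is ample on the minimal compactification, $Z$ lies in the zero locus of a non-zero modular form $f$ over $C$. This form is a finite $C$-linear combination of forms defined over $W$. For each of the finitely many $\cY$, property (c) and \eqref{eq:ST} give a series
\[ F = \sum_\alpha f_\alpha t^\alpha \in C \otimes_W W(R)[[t, T]]. \]
It satisfies $F_{y,w}(q(z) - 1) = f(\pi_w(z))$ for all $z$ in the residue disc determined by $y$. As $S_C$ is irreducible, $f$ does not vanish on any non-empty open subset of $S(C)$. So (a) shows that every $F_{y,w}$ is non-zero. By Theorem \ref{thm:local}, the union $\Sigma_Z$ of the finitely many resulting sets $\Sigma$ is nowhere dense in $C^d$.

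Let $x_0 \in S^{\ord}$. By (a) and (b), the function $\log q$ defines a homeomorphism $\ell$ from a neighbourhood $U$ of $x_0$ onto an open subset of $C^d$, such that the entries of $\ell(x)$ span $\cL(x)$ for all $x \in U$.

Suppose that $x \in U$ is isogenous to a point of $Z(C)$. That point has ordinary reduction, so it is $\pi_w(z)$ for some $w$ and some $z \in \cY(\cO)$, where $\cY$ is one of our affine schemes. Let $y_0$ be the reduction of $z$. For \emph{every} choice of $y$ above $y_0$, we have $F_{y,w}(q(z) - 1) = 0$, and the $d$-tuples $\ell(x)$ and $\log q(z)$ span the same $\Qp$-subspace of $C$. So they differ by an element of $\GL_d(\Qp)$, and hence $\ell(x) \in \Sigma_Z$.

Thus the points of $U$ which are isogenous to points of $Z(C)$ lie in the nowhere dense set $\ell^{-1}(\Sigma_Z)$. \qed

\subsection{Jacobians}

For $g \ge 4$ the Zariski closure of the locus of Jacobians is a proper subvariety of $S_C$, so we obtain the following.

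\begin{corollary}
 Let $g \ge 4$. There is a dense open subset of $S^{\ord}$ none of whose points is isogenous to a Jacobian.
\end{corollary}

Abelian varieties over $\overline{\QQ}$ isogenous to no Jacobian were shown to exist by Chai--Oort \cite{CO}, assuming the Andr\'e--Oort conjecture, and unconditionally by Tsimerman \cite{Tsimerman}; Masser and Zannier \cite{MZ} gave another proof. Since algebraic points are dense in $S(C)$, the corollary gives a purely local proof of their existence. It also shows that, for each toric rank, there is a non-empty open condition at one $p$-adic place which guarantees this property.

\begin{remark}
 Ordinarity is used to identify the deformation space with a formal torus, on whose logarithms all isogenies act linearly. For the other Newton polygons there is no such description in general, and our argument does not decide the conjecture there.
\end{remark}

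\end{document}
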